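\documentclass{article}
\usepackage{amssymb,amsmath,amsthm,stmaryrd}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{conjecture}[theorem]{Conjecture}
\numberwithin{equation}{section}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Art}{Art}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\diag}{diag}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\bA}{\mathbb A}
\newcommand{\bF}{\mathbb F}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bT}{\mathbb T}
\newcommand{\bZ}{\mathbb Z}
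\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cV}{\mathcal V}
\newcommand{\fm}{\mathfrak m}
\newcommand{\rb}{\overline{\rho}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\ab}{\mathrm{ab}}
\newcommand{\tS}{\widetilde{S}}
\newcommand{\tL}{\widetilde{\Lambda}}
\newcommand{\hot}{\mathbin{\widehat{\otimes}}}

\title{The non-abelian Leopoldt conjecture implies the Leopoldt conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that Hida's conjecture on the dimension of ordinary $p$-adic Hecke algebras for $\GL_n$ over CM fields implies Leopoldt's conjecture for every number field $K$ and every prime $p$. Khare and Thorne proved this implication when $K$ is totally real, Galois over $\bQ$ and disjoint from $\bQ(\zeta_p)$, and $p > [K:\bQ]$, assuming two further conjectures on Galois representations. We remove all of these hypotheses. More precisely, we construct unconditionally a Hecke algebra whose dimension exceeds the predicted value by at least the Leopoldt defect of $K$. The proof uses Taylor--Wiles places at which the residual Frobenius is not semisimple, and a potential automorphy theorem with good reduction away from $p$.
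\end{abstract}
\tableofcontents

\section{Introduction}

Fix a prime $p$, an integer $n \geq 2$, and an imaginary CM field $F$ of degree $2d$. A neat open compact subgroup $U \subset \GL_n(\bA_F^\infty)$ determines a manifold
\[ X_U = \GL_n(F) \backslash \GL_n(\bA_F) / U K_\infty Z_\infty, \]
where $K_\infty$ is a maximal compact subgroup of $\GL_n(F \otimes \mathbb R)$ and $Z_\infty$ is the center. By shrinking the level at $p$ and taking the limit of the ordinary parts of $p$-adic homology, one obtains Hida's module $H^*_\ord(U)$. It is finitely generated over the Iwasawa algebra $\Lambda$ of the diagonal torus of $\PGL_n$, and a Hecke algebra $\bT^S_\ord(U)$ acts on it. We follow \cite[\S 6]{KT} for these definitions. Here $\dim \Lambda[1/p] = 2(n-1)d$, and the defect is $l_0 = (n-1)d$.

Scholze \cite{Sch15} attaches a residual Galois representation to each maximal ideal $\fm \subset \bT^S_\ord(U)$, and $\fm$ is called non-Eisenstein when this representation is absolutely irreducible. The following is Hida's non-abelian Leopoldt conjecture \cite{Hid98}, in the form of \cite[Conjecture 7.2]{KT}.

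\begin{conjecture}[$\mathrm{NAL}(F,p,n)$]\label{conj}
If $\fm$ is non-Eisenstein, then $\dim_{\Lambda[1/p]} H^*_\ord(U)_\fm[1/p] = \dim \Lambda[1/p] - l_0$.
\end{conjecture}

For a number field $K$, let $\delta(K,p)$ be the dimension of the kernel of the $p$-adic logarithm $\cO_K^\times \otimes \bQ_p \to K \otimes \bQ_p$. Leopoldt's conjecture asserts that $\delta(K,p) = 0$. Our main result, which is unconditional, is as follows.

\begin{theorem}\label{main}
Let $K$ be any number field and $p$ any prime, and let $n \geq 2$ be a multiple of $[K : K \cap \bQ^\ab]$. Then there exist an imaginary CM field $F$, a good subgroup $U \subset \GL_n(\bA_F^\infty)$, and a non-Eisenstein maximal ideal $\fm \subset \bT^S_\ord(U)$ such that
\[ \dim_{\Lambda[1/p]} H^*_\ord(U)_\fm[1/p] \ \geq\ \dim \Lambda[1/p] - l_0 + \delta(K,p). \]
\end{theorem}

\begin{corollary}\label{cor}
Let $p$ be any prime and $n \geq 2$. If $\mathrm{NAL}(F,p,n)$ holds for all imaginary CM fields $F$, then Leopoldt's conjecture at $p$ holds for every number field of degree dividing $n$. Thus Conjecture \ref{conj} implies Leopoldt's conjecture in full.
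\end{corollary}

The corollary uses only the upper bound in Conjecture \ref{conj}. This bound also follows from the version of the conjecture in which $p$ is not inverted \cite[Conjecture 1.1]{KT}. We prove no new case of either Hida's or Leopoldt's conjecture.

Hida \cite{Hid98} found the link between the two conjectures, for totally real $K$, assuming automorphic induction of Hecke characters. Khare and Thorne \cite[Theorem 1.2]{KT} replaced automorphic induction by potential automorphy. They require $K$ to be totally real and Galois, with $K \cap \bQ(\zeta_p) = \bQ$ and $p > [K:\bQ]$, and they assume two conjectures on the Galois representations attached to torsion classes. Versions of these conjectures modulo a nilpotent ideal have since been proved in \cite{ACC}, and we use them. The ordinary lifting theorems of \cite{ACC} and \cite{MT} still require $p > n$ and an enormous or adequate residual image. (For other consequences of the non-abelian conjecture, see \cite{BGW}.)

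As in \cite{Hid98} and \cite{KT}, the large family comes from inducing characters from a degree $n$ extension $M/F$ with $K \subset M$. We must show that this family is seen by the Hecke algebra, and there are two new obstacles. If $M$ is not CM, then the family has no point of regular algebraic weight, so we must reach it from an unrelated automorphic lift of the residual representation $\rb$. If $p \leq n$, then $\rb$ need not be adequate. For example, if $M/F$ is Galois and $p \mid n$, the semisimple elements of the image of $\rb$ do not span the matrix algebra.

The proof has two new ingredients. The first is to allow Taylor--Wiles places $v$ at which $\rb(\Frob_v)$ has a cyclic vector but is not semisimple. Let $x_1, \dots, x_n$ be the eigenvalues of a lift $\Phi$ of Frobenius. We let a generator of tame inertia act as $1 + t \prod_{j \geq 2}(\Phi - x_j)$. The associated diamond operator is $1 + tr$, where $r = \prod_{j \geq 2}(x_1 - x_j)$. Since $r$ is not a unit, the usual level structure does not provide the variable $t$, and there is no evident bound on its cohomology as $v$ varies. We use a matrix factorization of $r$ to construct a representation of $\GL_n(F_v)$, flat over the variable $t$, whose fiber at $t = 0$ computes cohomology of level prime to $v$. We then patch as in \cite{CG}. Parahoric Taylor--Wiles levels go back to \cite{CHT} and \cite{Tho12}. Frobenius elements whose eigenvalues are distinct only in characteristic zero appear in \cite{Pan} and \cite{NT}; see also \cite{Tho26} for another approach to degenerate residual images.

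Our construction is compatible with Galois representations only where $pr \neq 0$, so we do not use Taylor's Ihara avoidance argument. The second ingredient replaces it. Qian \cite{Qia} showed that $\rb$ potentially has an ordinary automorphic lift, and we produce one which is unramified outside $p$. For this we add a variable to the Dwork family of \cite{HSBT}, so that its finite singularities have finite monodromy, and we refine Moret-Bailly's theorem on integral points.

The paper is organized as follows. Section \ref{s_alg} contains the algebraic construction, Section \ref{s_gal} the deformation theory, and Section \ref{s_hecke} the local representation theory. The patching argument is in Section \ref{s_hom}. Section \ref{s_pot}, which is independent of the preceding ones, treats potential automorphy. We prove Theorem \ref{main} in Section \ref{s_leo}.

\subsection{Notation}

We use the conventions of \cite{KT}. In particular $\Frob_v$ is geometric, $\Art$ sends uniformizers to geometric Frobenius elements, $\epsilon$ is the cyclotomic character, $S_p$ is the set of places above $p$, and $q_v$ is the order of the residue field $k(v)$. We fix $\iota : \overline{\bQ}_p \cong \mathbb C$ and write $r_\iota(\pi)$ for the Galois representation of a regular algebraic cuspidal $\pi$. We write $E$ for a sufficiently large coefficient field, with integers $\cO$, uniformizer $\varpi$ and residue field $k$, and put $\cO_c = \cO/\varpi^c$.

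A matrix over a field is \emph{cyclic} if it has a cyclic vector. A representation $\rb : G_F \to \GL_n(k)$ is \emph{decomposed generic} if there is a prime $l' \neq p$, totally split in $F$, such that for each $v \mid l'$, $\rb$ is unramified at $v$ and the eigenvalues of $\rb(\Frob_v)$ satisfy $\alpha_i/\alpha_j \neq l'$ for $i \neq j$.

\section{Preliminaries in commutative algebra}\label{s_alg}

We first recall two facts \cite[Lemmas 2.5 and 2.9]{KT}; the second is due to Calegari and Geraghty.

\begin{lemma}\label{l_cx}
Let $C$ be a bounded complex of finite free modules over a Noetherian local ring $R$.
\begin{enumerate}
\item If $C$ is concentrated in $a$ consecutive degrees and $f \in R$ kills $H_*(C)$, then $f^a$ is null-homotopic.
\item If $R$ is regular and $H_*(C \otimes R/\fm_R)$ is non-zero and concentrated in $a+1$ consecutive degrees, then the support of $H_*(C)$ contains a prime of height at most $a$.
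\end{enumerate}
\end{lemma}

The next lemma divides a deformation parameter $s$ by an element $r$.

\begin{lemma}\label{l_div}
Let $Z$ be a commutative algebra over a ring $A$, let $r \in Z$ and $N \geq 1$, and let $G$ be a group. Let $M$ be a $Z[s][G]$-module which is free over $A[s]/(s^{N+1})$, and let $M'$ be a $Z[G]$-module which is free over $A$. Suppose given $Z[G]$-linear maps $i : M' \to M/sM$ and $j : M/sM \to M'$ with $ij = r$ and $ji = r$. Then there is a $Z[t][G]$-module $V$, free over $A[t]/(t^N)$, such that $V/tV \cong M'$ and multiplication by $r$ on $V$ factors through $M[t]/(t^N, s - tr)$.
\end{lemma}

\begin{proof}
Let $L = \{ (a,b) \in M \oplus M' : \bar a = i(b) \}$, where $\bar a = a \bmod s$. Define $\sigma, \tau : M \to L$ by $\sigma(a) = (sa, 0)$ and $\tau(a) = (ra, j(\bar a))$. Then $\tau s = \sigma r$. Put
\[ \phi = \sigma - t\tau : M[t]/(t^N) \to L[t]/(t^N), \qquad V = \operatorname{coker} \phi. \]
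Then $V/tV = L/\sigma M = M'$. The projection $\mathrm{pr} : L \to M$ satisfies $\mathrm{pr} \circ \phi = s - tr$. We also have $\tau \circ (s - tr) = r\phi$ and $\tau \circ \mathrm{pr} = r$. So $\mathrm{pr}$ and $\tau$ induce the required factorization.

To prove freeness, choose $A$-module decompositions $M = M_1 \oplus s^N M$ and $L = \sigma(M_1) \oplus L_1$, with $L_1 \cong M'$. For $a \in M$, the element $\sum_{e=0}^{N-1} t^e r^e s^{N-e} a$ lifts $s^N a$, and it is killed by $\phi$, since the sum telescopes. Hence $\phi$ has the same image as its restriction to $M_1[t]/(t^N)$. The map $(M_1 \oplus L_1)[t]/(t^N) \to L[t]/(t^N)$ given by $\phi$ and the inclusion is an isomorphism modulo $t$, hence an isomorphism. Thus $V \cong L_1[t]/(t^N)$.
\end{proof}

\section{Galois deformation theory}\label{s_gal}

In this section $F$ is an imaginary CM field of degree $2d$ containing $\zeta_{p^3}$, and $F_\infty = F(\zeta_{p^\infty})$. Put $\nu = n(n-1)/2$. We fix an absolutely irreducible $\rb : G_{F,S_p} \to \GL_n(k)$, all of whose eigenvalues lie in $k$. We assume that for each $v \in S_p$, $\rb|_{G_{F_v}}$ is trivial and $d_v = [F_v : \bQ_p] > \nu$.

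\subsection{Ordinary deformations}

For $v \in S_p$, let $\Lambda_v$ be the completed group ring of $(G_{F_v}^\ab(p)/\text{torsion})^n$, with universal characters $\chi_{v,1}, \dots, \chi_{v,n}$. It is a power series ring over $\cO$ in $n(d_v+1)$ variables. Put $\Lambda_p = \widehat{\bigotimes}_v \Lambda_v$, and let $R^\square$ be the $\Lambda_p$-algebra classifying tuples $(\rho_v)_{v \in S_p}$ of liftings of the trivial representations of the $G_{F_v}$.

Let $\mathcal G$ be the projective $R^\square$-scheme parametrizing, for each $v$, a $\rho_v$-stable increasing full flag with graded characters $\chi_{v,1}, \dots, \chi_{v,n}$. Let $R^\triangle$ be the reduced quotient of $R^\square$ whose spectrum is the image of $\mathcal G$. The following argument is that of \cite[\S 3.3.2]{Tho15}; we include it in order to cover all $p$.

\begin{proposition}\label{p_ord}
$R^\triangle$ is a domain of dimension at most $1 + n^2 \# S_p + n(n+1)d$.
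\end{proposition}

\begin{proof}
Let $R_v^B$ classify upper triangular liftings with diagonal $(\chi_{v,j})_j$. The maximal pro-$p$ quotient of $G_{F_v}$ has $d_v + 2$ generators and one relation. So $R_v^B$ is a power series ring over $\Lambda_v$ in $(d_v+2)\nu$ variables modulo $\nu$ equations, one for each $i < j$. The $(i,j)$ equation is a linear form in the $(i,j)$ entries of the generators, plus terms involving only entries nearer the diagonal. The quotient of $\Lambda_v$ by the coefficients of this form is $H^2(F_v, \Lambda_v(\chi_{v,i}/\chi_{v,j}))$. By local duality, it is supported on the locus $\chi_{v,i}/\chi_{v,j} = \epsilon$. The Jacobian therefore has full rank away from these loci.

Modulo $\varpi$, these loci have codimension $d_v + 1 \geq \nu + 2$ in the power series ring. It follows that $R_v^B$ is a flat complete intersection over $\cO$, and that they have codimension at least 2 in its special fiber. Hence $R^B = \widehat{\bigotimes}_v R_v^B$ is Cohen--Macaulay and regular in codimension one, so it is normal.

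Up to unramified extension of $\cO$, the completed local ring of $\mathcal G$ at any closed point is a power series ring over $R^B$ in $\nu \# S_p$ variables. Thus $\mathcal G$ is normal, of dimension $1 + \sum_v (n(d_v+1) + (d_v+2)\nu)$, which is the stated number. Its closed fiber is a product of flag varieties, so $\mathcal G$ is connected, hence irreducible.
\end{proof}

We will use the following criterion \cite[Lemma 6.2.11]{ACC}. Over a field, a flag as above exists if the characters $\chi_{v,j}$ are pairwise distinct and, for all $g, g_1, \dots, g_n \in G_{F_v}$,
\begin{equation}\label{e_ord}
\det(X - \rho_v(g)) = \prod_j (X - \chi_{v,j}(g)), \qquad (\rho_v(g_1) - \chi_{v,1}(g_1)) \cdots (\rho_v(g_n) - \chi_{v,n}(g_n)) = 0.
\end{equation}

\subsection{Auxiliary places}\label{ss_aux}

If $\rb(\sigma)$ is cyclic, with characteristic polynomial $(X - \alpha)P^\flat(X)$, put $e_{\sigma,\alpha} = P^\flat(\rb(\sigma))$. This matrix has rank one: it is the product of a right and a left $\alpha$-eigenvector.

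\begin{definition}
We say that $\rb$ is cyclically adequate if $\rb|_{G_{F_\infty}}$ is absolutely irreducible and, for each non-zero $\psi \in H^1(F_\infty, \ad \rb)$, there are $\sigma \in G_{F_\infty}$ with $\rb(\sigma)$ cyclic and an eigenvalue $\alpha$ such that $\tr(e_{\sigma,\alpha} \psi(\sigma)) \neq 0$.
\end{definition}

The trace depends only on the class of $\psi$, and the condition is invariant under twisting $\rb$.

\begin{lemma}\label{l_mon}
Suppose that $\Gamma = \rb(G_{F_\infty})$ consists of monomial matrices, permutes the coordinate lines transitively, and contains the diagonal group $\mu_l^n$ for a prime $l > \max(n,p)$. Then $\rb$ is cyclically adequate.
\end{lemma}

\begin{proof}
Irreducibility is clear. A monomial matrix is a sum of cyclic blocks, one for each cycle of its permutation, and the eigenvalues of a block have the same $n!$-th power. Since $l > n$, we can scale the blocks by elements of $\mu_l$ so that these powers are distinct. Call the resulting matrix separated. A separated matrix is cyclic, and if $\alpha$ belongs to the cycle $I$, then the non-zero entries of $e_{\sigma,\alpha}$ are exactly those in $I \times I$.

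Write $\ad \rb = \mathfrak t \oplus \mathfrak o$ (diagonal and off-diagonal matrices). The group $\mu_l^n$ acts on the matrix units $E_{ij} \in \mathfrak o$ by distinct non-trivial characters, so $H^1(\Gamma, \mathfrak o) = 0$. Suppose that $\psi$ has non-zero component in $H^1(F_\infty, \mathfrak o)$. Then the span of its values on $H = \ker \rb|_{G_{F_\infty}}$ is a $\Gamma$-submodule not contained in $\mathfrak t$, so it contains some $E_{ij}$ with $i \neq j$. Choose $\sigma$ with $\rb(\sigma)$ separated and with $i,j$ in the same cycle, and let $\alpha$ belong to this cycle. Then $\tr(e_{\sigma,\alpha}\psi(\tau)) \neq 0$ for some $\tau \in H$, and one of $\sigma$, $\tau\sigma$ has the required property.

Otherwise we may assume that $\psi$ has values in $\mathfrak t$. By Shapiro's lemma, $\sigma \mapsto \psi(\sigma)_{11}$ is a non-zero homomorphism from the stabilizer of the first line to $k$. Take $\sigma$ outside its kernel. Multiplying by the $p$-th power of an element with image in $\mu_l^n$, we can make $\rb(\sigma)$ separated. We then take $\alpha$ in the cycle $\{1\}$.
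\end{proof}

Assume from now on that $\rb$ is cyclically adequate, and fix a lifting $\rho_0 : G_{F,S_p} \to \GL_n(\cO)$.

\begin{lemma}\label{l_sigma}
There are $\sigma_1, \dots, \sigma_\mu \in G_{F_\infty}$ with $\rb(\sigma_i)$ cyclic, and eigenvalues $\alpha_i$ of $\rb(\sigma_i)$, with the following properties, where $e_i = e_{\sigma_i,\alpha_i}$.
\begin{enumerate}
\item Each $\rho_0(\sigma_i)$ has distinct eigenvalues.
\item The common kernel of the forms $\psi \mapsto \tr(e_i \psi(\sigma_i))$ on $H^1(G_{F,S_p}, \ad \rb)$ has dimension 1.
\end{enumerate}
\end{lemma}

\begin{proof}
The kernel of restriction to $F_\infty$ is $H^1(\bZ_p, k)$, of dimension 1. Given $\psi$ outside it, take $(\sigma, \alpha)$ as in the definition. Let $H \subset G_{F_\infty}$ be an open subgroup on which $\rb$ and $\psi$ are trivial. It suffices to find an element with distinct eigenvalues in $\rho_0(H\sigma)$.

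The Zariski closure $\mathbf G$ of $\rho_0(G_{F_\infty})$ acts irreducibly, so it is reductive. Semisimple elements are dense in every component of $\mathbf G$. Indeed, if $g = g_s g_u$ is a Jordan decomposition, then $g_u$ lies in the connected reductive group $Z_{\mathbf G}(g_s)^\circ$, in which semisimple elements are dense. Now $\rho_0(\sigma)$ is cyclic by Nakayama's lemma, and cyclicity is an open condition. So the component of $\rho_0(\sigma)$ contains a cyclic semisimple element, and the discriminant does not vanish identically on it. The Zariski closure of $\rho_0(H\sigma)$ contains this component.
\end{proof}

Fix a finite set $S \supset S_p$ of finite places. By Chebotarev's theorem, we can choose sets $Q_N = \{ v_{1,N}, \dots, v_{\mu,N} \}$ ($N \geq 1$) of $\mu$ places outside $S$, of degree one over $\bQ$, with Frobenius lifts $\phi_{i,N}$ which tend to $\sigma_i$ in $G_{F,S_p}$ as rapidly as we wish. Then $q_{v_{i,N}} \to 1$ in $\bZ_p$. We may assume that $\rb$, and every cocycle $G_{F,S_p} \to \ad \rb$, takes the same value on $\phi_{i,N}$ as on $\sigma_i$. Let $\tau_{i,N}$ be an element of inertia at $v_{i,N}$ generating its maximal pro-$p$ quotient.

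Let $\rho_N : G_{F, S \cup Q_N} \to \GL_n(R_N)$ represent the universal deformation of $\rb$, with no local conditions. Put
\[ \Phi_{i,N} = \rho_N(\phi_{i,N}), \qquad \Sigma_{i,N} = \rho_N(\tau_{i,N}), \qquad B_N^0 = R_N \hot \mathcal T \hot \Lambda_p. \]
Here $\mathcal T$ is the power series ring in $n^2 \# S_p - 1$ variables for which $R_N \hot \mathcal T$ classifies $S_p$-framed deformations, as in \cite[Lemma 4.6]{KT}. For $v \in S$ we write $\rho_{N,v}$ for the restriction of $\rho_N$ to $G_{F_v}$, conjugated by the framing if $v \in S_p$.

\begin{proposition}\label{p_rigid}
Let $g = \mu - n^2 d$. There are $y_{1,N}, \dots, y_{g,N} \in \fm_{B_N^0}$ with the following property. Let $A$ be a local $\cO$-algebra of finite order, and let $f, f_0 : B_N^0 \to A$ be local homomorphisms which agree on the $y_{j,N}$ and on $\rho_{N,v}$, $\chi_{v,j}$ for $v \in S_p$. Suppose that:
\begin{enumerate}
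\item $f_0 \rho_N$ is unramified outside $S_p$, and $f\rho_N$ is unramified outside $S_p \cup Q_N$.
\item $f(\Sigma_{i,N}) = 1 + t_i Y_i$, where $t_i \in A$ and $Y_i \in M_n(A)$ lifts $e_i$.
\end{enumerate}
Then $f = f_0$ and every $t_i$ is zero.
\end{proposition}

\begin{proof}
For $v = v_{i,N}$, let $\mathcal L_v \subset H^1(F_v, \ad \rb)$ consist of the classes whose value on $\tau_{i,N}$ lies in $k e_i$. It has dimension $h^0(F_v, \ad \rb) + 1$. We have $\ad \rb(1) \cong \ad \rb$, and under the trace pairing $\mathcal L_v^\perp$ consists of the unramified classes $\psi$ with $\tr(e_i \psi(\phi_{i,N})) = 0$.

Let $\mathrm{Sel} \subset H^1(G_{F,S_p \cup Q_N}, \ad \rb)$ be defined by the conditions $0$ at $S_p$ and $\mathcal L_v$ at $Q_N$. Its dual Selmer group has dimension 1, by Lemma \ref{l_sigma}. The two global $H^0$ terms in the Greenberg--Wiles formula cancel, so $\dim \mathrm{Sel} = 1 + \mu - n^2 \# S_p - n^2 d$. Consider the space $\mathcal H$ of homomorphisms $B_N^0 \to k[\varepsilon]/(\varepsilon^2)$ which make $\rho_{N,v}$ and $\chi_{v,j}$ trivial for $v \in S_p$ and whose class lies in $\mathrm{Sel}$. It has dimension $\dim \mathrm{Sel} + n^2 \# S_p - 1 = g$. Choose the $y_{j,N}$ to be coordinates on $\mathcal H$.

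Let $I \subset \fm_A$ be the ideal generated by the values of $f - f_0$. It contains $t_i$, because $Y_i$ has a unit entry. Modulo $\fm_A I$, the map $f - f_0$ is a derivation. Its composite with any $k$-linear form on $I/\fm_A I$ is an element of $\mathcal H$ with vanishing coordinates. So $I = \fm_A I$, and $I = 0$.
\end{proof}

\section{Interlude on $q$-adic parahoric Hecke algebras}\label{s_hecke}

Let $v \nmid p$, $G = \GL_n(F_v)$ and $A = \cO_N$. Let $\cB \subset \cP \subset \cK = \GL_n(\cO_{F_v})$ be the upper triangular Iwahori subgroup and the parahoric subgroup of type $(1, n-1)$. The top left entry defines maps from $\cB$ and $\cP$ to $\Delta = k(v)^\times(p)$, with kernels $\cB_1$ and $\cP_1$. Let $\gamma$ generate $\Delta$ and put $s = \gamma - 1$. We assume that $q_v$ is so close to 1 that a square root of it maps to 1 in $A$, and that $\omega(s) = (1+s)^{\#\Delta} - 1$ is divisible by $s^{N+1}$ in $A[s]$.

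Let $W = S_n$, and let $W'$ be the stabilizer of 1. Write $\cO[\bZ^n] = \cO[x_1^{\pm 1}, \dots, x_n^{\pm 1}]$, and define
\[ Z_0 = \cO[\bZ^n]^W, \quad Z = \cO[\bZ^n]^{W'}, \quad P^\flat(X) = \prod_{j \geq 2}(X - x_j) = \sum_a b_a X^a, \quad r = P^\flat(x_1). \]
The ring $Z$ is free over $Z_0$, with basis $1, x_1, \dots, x_1^{n-1}$.

We regard $A[G/J]$ as a space of compactly supported functions on $G$, on which the Hecke algebra of $J$ acts by right convolution. By the Bernstein presentation (as in \cite[Lemma 5.1]{KT}), this gives an action of $\bZ^n \rtimes W$ on $A[G/\cB]$. The element $x_1 \cdots x_j$ acts by the double coset of $\diag(\varpi_v, \dots, \varpi_v, 1, \dots, 1)$, with $j$ entries $\varpi_v$. We write these operators on the left.

Similarly $(\Delta \times \bZ^n) \rtimes W'$ acts on $A[G/\cB_1]$. Indeed, the corresponding double cosets are invertible at this level \cite[\S 2.2]{ACC}, so the Hecke algebra of the Levi subgroup $\GL_1 \times \GL_{n-1}$ maps to that of $G$ \cite[II.6]{Vig}, and we apply the Bernstein presentation for $\GL_{n-1}$. The two actions are compatible with the projection $A[G/\cB_1] \to A[G/\cB]$.

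The submodules $A[G/\cP_1] \subset A[G/\cB_1]$ and $A[G/\cP] \subset A[G/\cB]$ are the images of $\sum_{w \in W'} w$, so $Z$ acts on them. The submodule $A[G/\cK] \subset A[G/\cB]$ is the image of $\sum_{w \in W} w$. So $Z_0$ acts on it, the elementary symmetric functions acting as the usual operators $T_v^j$.

\begin{proposition}\label{p_V}
There is a $Z[t][G]$-module $V$, free over $A[t]/(t^N)$, such that:
\begin{enumerate}
\item $V/tV \cong Z \otimes_{Z_0} A[G/\cK]$.
\item Multiplication by $(n-1)!\, r$ on $V$ factors through $V' = A[G/\cB_1][t]/(t^N, s - tr)$.
\end{enumerate}
Moreover, $V'$ is free over $A[t]/(t^N)$, and it has a left resolution by copies of $A[G/\cB_1][t]/(t^N)$ whose differentials are given by elements of $Z[s,t]$.
\end{proposition}

\begin{proof}
Put $M = A[G/\cP_1]/(s^{N+1})$ and $M' = Z \otimes_{Z_0} A[G/\cK]$. Then $M$ is free over $A[s]/(s^{N+1})$, and $M/sM = A[G/\cP]$. Let $\mathrm{Tr} = \sum_{w \in W/W'} w : A[G/\cP] \to A[G/\cK]$, and define
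\[ i(z \otimes f) = zf, \qquad j(f) = \sum_a b_a \otimes \mathrm{Tr}(x_1^a f). \]
The element $\sum_a b_a \otimes x_1^a$ of $Z \otimes_{Z_0} Z$ is killed by $1 \otimes x_1 - x_1 \otimes 1$, because $(X - x_1)P^\flat(X)$ has coefficients in $Z_0$ and vanishes at $x_1$. So $j$ is $Z$-linear. Since $P^\flat(x_j) = 0$ for $j \geq 2$, we find
\[ ij(f) = \sum_{w \in W/W'} P^\flat(x_{w(1)}) wf = rf, \qquad ji(1 \otimes f) = \sum_a b_a (x_1^a + \dots + x_n^a) \otimes f = r \otimes f. \]
Lemma \ref{l_div} now provides $V$. Multiplication by $(n-1)!$ on $A[G/\cP_1]$ factors through $A[G/\cB_1]$, which gives (2).

For the last assertion, note that $\omega(tr) = 0$ modulo $(\varpi^N, t^N)$. We can therefore write $\omega(s) = (s - tr)\omega'$ with $\omega' \equiv \omega(s)/s \bmod t$. Consider the periodic complex with terms $A[G/\cB_1][t]/(t^N)$ and differentials alternately $s - tr$ and $\omega'$. It is exact modulo $(\varpi, t)$, because $k[G/\cB_1]$ is free over $k[\Delta]$. Its terms are free over the Artinian ring $A[t]/(t^N)$, so it is exact and its differentials have free cokernels.
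\end{proof}

\section{Ordinary homology}\label{s_hom}

\subsection{Set-up}\label{ss_setup}

Let $F$ be an imaginary CM field of degree $2d$ which contains $\zeta_{p^3}$ and an imaginary quadratic field in which $p$ splits. Let $\pi$ be a regular algebraic cuspidal automorphic representation of $\GL_n(\bA_F)$ of weight 0, and let $\rho_0 = r_\iota(\pi)$ have reduction $\rb$. We take $E$ large enough to contain all eigenvalues of $\rho_0$. We assume:
\begin{itemize}
\item[(a)] $\rb$ is cyclically adequate and decomposed generic.
\item[(b)] For $v \mid p$, $\pi_v$ is the Steinberg representation, $\rb|_{G_{F_v}}$ is trivial, and $[F_v : \bQ_p] > n(n-1)/2$.
\item[(c)] For finite $v \nmid p$, $\pi_v$ and $\rho_0|_{G_{F_v}}$ are unramified, and no two eigenvalues of $\rho_0(\Frob_v)$ have ratio $q_v$.
\end{itemize}
Let $S$ be the set of places above $p$, above the primes ramified in $F$, and above two further primes. Let $U_v$ be the principal congruence subgroup for $v \in S - S_p$ and $\GL_n(\cO_{F_v})$ for $v \notin S$. Put $U^p = \prod_{v \nmid p} U_v$. All the levels used below are then neat.

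Let $\bT^S$ be the polynomial $\cO$-algebra on the operators $T_v^j$ ($v \notin S$) and $\mathbf U_v^j$ ($v \in S_p$) of \cite[\S 6.2]{KT}. The $\mathbf U_v^j$ act as 1 on the Iwahori invariants of the Steinberg representation. Let $\fm \subset \bT^S$ be the maximal ideal determined by $\pi$. Omitting finitely many places from $\bT^S$ does not change the localization of homology at $\fm$, by the argument of \cite[Lemma 6.20]{KT}.

We work first with the spaces $\widetilde X_U = \GL_n(F) \backslash \GL_n(\bA_F)/U K_\infty \mathbb R^\times$ of \cite{ACC}, of dimension $D = n^2 d - 1$. For a $\GL_n(F)$-module $\cV$, let $C(\cV)$ be the bar complex computing $H_*(\GL_n(F), \cV)$. Its terms are direct sums of copies of $\cV$, and endomorphisms of $\cV$ act on the complex itself. For neat $U$, the complex $C(\cO[\GL_n(\bA_F^\infty)/U])$ computes $H_*(\widetilde X_U, \cO)$ with its Hecke action.

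Let $T_p = \prod_{v \mid p} (\cO_{F_v}^\times)^n$ and $\tL = \cO\llbracket T_p/\text{torsion} \rrbracket$. Let $J(b) \subset \prod_{v \mid p} \GL_n(\cO_{F_v})$ consist of the matrices which are upper triangular unipotent modulo $\varpi_v^b$. For a local $\tL$-algebra $A$ of finite order, take $b$ so large that $T_p \cap J(b)$ maps trivially to $A$, and put
\[ \cV_p(A) = \cO[\GL_n(F \otimes \bQ_p)/J(b)] \otimes_{\cO[T_p]} A, \qquad H_*(A) = H_*\big(C(\cV_p(A) \otimes \cO[\GL_n(\bA_F^{p,\infty})/U^p])\big)_\fm. \]
The module $\cV_p(A)$ is free over $A$. The group $H_*(A)$ is finite and vanishes above degree $D$. It is independent of $b$ by Hida's lemma (cf.\ \cite[Lemma 6.10]{KT}).

We relate characters $\chi_{v,j}$ to Hecke operators by the formulae
\begin{equation}\label{e_chars}
(\epsilon^{j-1}\chi_{v,j})(\Art u) = \diag(1, \dots, u, \dots, 1) \in T_p, \qquad (\epsilon^{j-1}\chi_{v,j})(\Art \varpi_v) = \mathbf U_v^j/\mathbf U_v^{j-1},
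\end{equation}
where $u \in \cO_{F_v}^\times$ is in position $j$. In particular, $\Lambda_p$ is a $\tL$-algebra.

\subsection{Galois representations}

Let $Q$ be a finite set of places outside $S$, of degree one over $\bQ$, which satisfy the assumption of \S\ref{s_hecke} for some $N$. Put $H' = H_*(\widetilde X_{U'}, \cO_N)_\fm$, where $U'$ is $J(b)$ at $p$, $\cB_1$ at $Q$, and $U_v$ elsewhere. Let $\bT'$ be the algebra of endomorphisms of $H'$ generated by $\bT^{S \cup Q}$, $T_p$, and the groups $\Delta \times \bZ^n$ at the places of $Q$. We quote the following from \cite[Theorems 2.4.10, 3.1.1 and 5.5.1]{ACC}, dualized to homology. These results place no restriction on $p$.

\begin{theorem}\label{t_acc}
\begin{enumerate}
\item At Iwahori level at $p$ and level $U^p$ away from $p$, the localization $H_*(\widetilde X_U, \cO)_\fm[1/p]$ is concentrated in $nd$ consecutive degrees, and the Hecke eigenvalues of $\pi$ occur in it.
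\item There are an ideal $J \subset \bT'$, nilpotent of exponent bounded in terms of $n$ and $d$, and a representation $\rho : G_{F,S \cup Q} \to \GL_n(\bT'/J)$, such that:
\begin{itemize}
\item for $v \notin S \cup Q$, $\det(X - \rho(\Frob_v)) = \sum_j (-1)^j q_v^{j(j-1)/2} T_v^j X^{n-j}$;
\item for $v \in S_p$, the relations (\ref{e_ord}) hold with the characters (\ref{e_chars});
\item for $v \in Q$, an element of the Weil group with image $\Art(\varpi_v^a u)$ has characteristic polynomial $(X - \langle u \rangle x_1^a) \prod_{j \geq 2}(X - x_j^a)$, where $\langle u \rangle \in \Delta$ is the image of the unit $u$.
\end{itemize}
\end{enumerate}
\end{theorem}

(The last two properties come from different theorems. The representations they provide are conjugate modulo the sum of the two nilpotent ideals, by \cite{Car}.)

\subsection{The Taylor--Wiles argument}

\begin{theorem}\label{t_lift}
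Let $\rho : G_{F,S_p} \to \GL_n(\cO)$ lift $\rb$. Suppose that for each $v \mid p$, $\rho|_{G_{F_v}}$ preserves a full flag whose graded characters $\chi_{v,j}$ have values in $1 + p^2\cO$. Let $\kappa : \tL \to \cO$ be the weight they define by (\ref{e_chars}), and write $\cO_c(\kappa)$ for the resulting $\tL$-algebra $\cO_c$. Then no non-zero element of $\cO$ kills all of the groups $H_*(\cO_c(\kappa))$, $c \geq 1$.
\end{theorem}

\begin{proof}
We use the sets $Q_N$ of \S\ref{ss_aux}, chosen so that \S\ref{s_hecke} applies to $v_{i,N}$ with coefficients $\cO_N$. We take $\varpi_v$ and $\gamma$ to correspond to $\phi_{i,N}$ and $\tau_{i,N}$. The objects of \S\ref{s_hecke} at this place are written $Z_i$, $V_i$, $V'_i$, $s_i$, $t_i$, $r_i$, $x_{i,1}$, $P_i^\flat$.

\emph{Step 1: the complexes.} Put
\[ S_\infty = (\tL \hot \mathcal T)\llbracket t_1, \dots, t_\mu \rrbracket, \qquad S_N = S_\infty/\fm_{S_\infty}^N, \qquad R_\infty = R^\triangle\llbracket y_1, \dots, y_g \rrbracket. \]
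By Proposition \ref{p_ord}, $R_\infty$ is a domain and
\begin{equation}\label{e_dim}
\dim R_\infty \leq 1 + n^2 \# S_p + nd + \mu = \dim S_\infty - (nd - 1).
\end{equation}
Let $\widehat Z$ be the completion of $\bigotimes_i Z_i$ at the maximal ideal where $x_{i,1} = \alpha_i$ and $(X - \alpha_i)P_i^\flat = \det(X - \rb(\sigma_i))$. Define
\[ \bT_N = S_\infty \otimes_\cO \bT^{S \cup Q_N} \otimes_\cO \bigotimes\nolimits_i Z_i, \qquad B_N = (B_N^0 \hot \widehat Z)\llbracket t_1, \dots, t_\mu \rrbracket. \]
Characteristic polynomials of Frobenius elements and (\ref{e_chars}) define an $S_\infty$-algebra map $\bT_N \to B_N$. It has dense image, since $R_N$ is generated by traces \cite{Car}. Let $\fm_N \subset \bT_N$ be the preimage of the maximal ideal.

The tangent spaces of the $B_N$ have bounded dimension. So for some $h$ independent of $N$ we can choose $z_{1,N}, \dots, z_{h,N} \in \fm_N$ which define a surjection
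\[ \tS = S_\infty\llbracket z_1, \dots, z_h \rrbracket \to B_N. \]
We include among them the $x_{i,1}$ and the coefficients of the $P_i^\flat$, minus constants. We can thus regard these, and $r = \prod_i r_i$, as elements of $\tS$.

Now define
\[ \cV_N = \Big( \cV_p(S_N) \otimes_{\cO[t_1, \dots, t_\mu]} \bigotimes\nolimits_i V_i \Big) \otimes_\cO \cO[\GL_n(\bA_F^{p,Q_N,\infty})/U^{p,Q_N}], \qquad \cC_N = C(\cV_N)_{\fm_N}. \]
This is a complex of $\bT_N$-modules which are flat over $S_N$. Let $A$ be a local $S_N$-algebra of finite order in which every $t_i$ is zero. Proposition \ref{p_V}(1) shows that
\begin{equation}\label{e_fiber}
H_*(\cC_N \otimes_{S_N} A) \text{ is a direct summand of } H_*(A)^{n^\mu}.
\end{equation}
Taking $A = k$, we see that $H_*(\cC_N)$ is finite and vanishes above degree $D$.

Let $C_N$ be a minimal free resolution over $S_N\llbracket z \rrbracket$ of $\cC_N \otimes_{S_N[z]} S_N\llbracket z \rrbracket$, where $z_j$ acts as $z_{j,N}$. It has the same homology as $\cC_N$. For a local map $f : S_N\llbracket z \rrbracket \to A$ to a ring of finite order, there is a quasi-isomorphism with a Koszul complex:
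\begin{equation}\label{e_kos}
C_N \otimes_f A \simeq \mathrm{Kos}\big( (z_{j,N} - f(z_j))_j ;\ \cC_N \otimes_{S_N} A \big).
\end{equation}
By (\ref{e_fiber}) and (\ref{e_kos}) for $A = k$, the complex $C_N$ is concentrated in degrees $[0, D+h]$ and its rank is bounded independently of $N$.

\emph{Step 2: the relations.} Let $\mathfrak r_N \subset B_N$ be the ideal generated by the relations (\ref{e_ord}) for $v \in S_p$ and by
\begin{equation}\label{e_tw}
\det(X - \Phi_{i,N}) = (X - x_{i,1})P_i^\flat(X), \qquad \tr\big(\Phi_{i,N}^a(\Sigma_{i,N} - 1)\big) = t_i r_i x_{i,1}^a \quad (0 \leq a < n).
\end{equation}
We claim that there is $e$, independent of $N$, such that $(n-1)!^\mu\, r f^e$ kills $H_*(C_N)$ whenever $f \in \tS$ maps into $\mathfrak r_N$.

Take $\bT'$ and $J$ from Theorem \ref{t_acc} with $Q = Q_N$. Let $\mathfrak k$ be the kernel of the map from $\bT_N$ to the localization at $\fm_N$ of
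\[ \big( \bT'/J \otimes_{\cO[T_p]} S_N \big)/(s_i - t_i r_i)_i. \]
By that theorem and \cite{Car}, the map $\bT_N \to \bT_N/\mathfrak k$ factors through $B_N/\mathfrak r_N$. So $f$ acts on $H_*(\cC_N)$ as an element of $\mathfrak k$.

Define $\cC'_N$ like $\cC_N$, using $V'_i$ in place of $V_i$. Resolve each $V'_i$ as in Proposition \ref{p_V}, and resolve $S_N$ by free $\cO_N[T_p/(T_p \cap J(b))]$-modules. The two resulting spectral sequences show that, for $j \leq D$, the group $H_j(\cC'_N)$ has a Hecke-stable filtration of length at most $(D+1)^2$ whose graded pieces are subquotients of sums of copies of $H'$. The elements $s_i - t_i r_i$ act as zero on $\cC'_N$. Hence a bounded power of $\mathfrak k$ kills $H_j(\cC'_N)$ for $j \leq D$. Multiplication by $(n-1)!^\mu\, r$ on $\cC_N$ factors through $\cC'_N$, and the claim follows.

\emph{Step 3: the limit.} Following \cite{Sch18}, fix a non-principal ultrafilter on the set of $N$. Limits and the phrase `almost all $N$' refer to it. Since $\tS$ is compact, every sequence in it has a limit. Lifting the differentials of $C_N$ to matrices over $\tS$ and taking limits, we obtain a bounded complex $C_\infty$ of finite free $\tS$-modules.

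Let $I_\infty$ be the ideal of limits of sequences $f_N \in \ker(\tS \to B_N)$, and put $B_\infty = \tS/I_\infty$. Modulo any given power of $\fm_{\tS}$, we have $C_\infty = C_N$ and $B_\infty = B_N$ for almost all $N$. We obtain limits $\Phi_i$, $\Sigma_i$, $y_j$, $\chi_{v,j}$ and $\rho_v$ ($v \in S$) with coefficients in $B_\infty$. The representations are continuous, because the groups $G_{F_v}$ are topologically finitely generated. As $q_{v_{i,N}} \to 1$, the tame relation shows that $\Phi_i$ and $\Sigma_i$ commute.

By Step 2 and Lemma \ref{l_cx}(1), if $f_N$ maps into $\mathfrak r_N$, then a bounded power of $(n-1)!\, r f_N$ is null-homotopic on $C_N$. We can take the limit of the homotopies. Consequently, any prime in the support of $H_*(C_\infty)$ which does not contain $pr$ contains $I_\infty$, and the relations (\ref{e_ord}) and (\ref{e_tw}) hold for the limits modulo this prime.

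\emph{Step 4: a component through $\pi$.} Define $\xi_N : B_N \to \cO$ using the representation $\rho_0$ and the characters $\chi_{v,j} = \epsilon^{1-j}$. Send the $t_i$ and the framing variables to 0, and send $x_{i,1}$, $P_i^\flat$ to a factorization of $\det(X - \rho_0(\phi_{i,N}))$ with $x_{i,1}$ lifting $\alpha_i$. Let $\xi = \lim \xi_N : \tS \to B_\infty \to \cO$. The matrix $\xi(\Phi_i)$ has the eigenvalues of $\rho_0(\sigma_i)$, which are distinct. In particular $\xi(r) \neq 0$.

The weight of $\xi_N$ is trivial. For $c \leq N$, the complex $C_N \otimes_{\xi_N} \cO_c$ is therefore the reduction modulo $\varpi^c$ of a complex $\mathcal E_N$ over $\cO$. This complex is obtained from the chain complex in Theorem \ref{t_acc}(1) by extending scalars from $Z_0$ to $Z$ at each place of $Q_N$, localizing at $\fm_N$, and forming the Koszul complex on the $z_{j,N} - \xi_N(z_j)$. (Here $Z_0$ acts so that $\prod_j (X - x_j)$ is the Hecke polynomial of Theorem \ref{t_acc}(2).)

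The eigenvalues of $\pi$ occur in rational homology, so $\mathcal E_N[1/p]$ is not acyclic. Hence $H_*(C_N \otimes_{\xi_N} \cO_c)$ contains a copy of $\cO_c$. By (\ref{e_fiber}), (\ref{e_kos}) and Theorem \ref{t_acc}(1), outside a fixed range of $nd + h$ consecutive degrees this homology is killed by a power of $p$ independent of $N$ and $c$. It follows that $H_*(C_\infty \otimes_\xi E)$ is non-zero and concentrated in this range.

By Lemma \ref{l_cx}(2), the support of $H_*(C_\infty)$ contains a prime $\mathfrak q \subset \ker \xi$ of height at most $nd + h - 1$. Put $\cD = \tS/\mathfrak q$. Then (\ref{e_dim}) gives $\dim \cD \geq \dim R_\infty$.

\emph{Step 5: the component is finite over $R_\infty$.} Since $pr \notin \mathfrak q$, the domain $\cD$ is a quotient of $B_\infty$ in which (\ref{e_ord}) and (\ref{e_tw}) hold. We examine the three kinds of place.

For $v \in S_p$, the characters $\chi_{v,j}$ are distinct over $\cD$, since they are distinct at $\xi$. The criterion (\ref{e_ord}) and the elements $y_j$ then give a map $R_\infty \to \cD$.

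For $v \in S - S_p$, the representation $\rho_v$ is unramified over $\cD$. Indeed, let $\Phi$ be the image of a Frobenius lift and $1 + Y$ a generator of the image of inertia. Let $\mathfrak b$ be the ideal generated by the entries of $Y$ in the localization of $\cD$ at $\ker \xi$; it is a proper ideal. The tame relation gives $\Phi^{-1} Y \Phi \equiv q_v Y \bmod \mathfrak b^2$. By (c), the operator $Y \mapsto \Phi^{-1} Y \Phi - q_v Y$ is invertible. So $\mathfrak b = \mathfrak b^2$, and $Y = 0$.

Finally, $\Phi_i$ has distinct eigenvalues and commutes with $\Sigma_i$. So $\Sigma_i$ lies in the \'etale algebra generated by $\Phi_i$ over the fraction field of $\cD$, on which the trace form is non-degenerate. Since $\tr(\Phi_i^a P_i^\flat(\Phi_i)) = r_i x_{i,1}^a$, the relations (\ref{e_tw}) give
\[ \Sigma_i = 1 + t_i P_i^\flat(\Phi_i), \]
and $P_i^\flat(\Phi_i)$ lifts $e_i$.

Thus, given a local map from $\cD$ to a ring $A$ of finite order, the induced map $f : B_N^0 \to A$ satisfies the conditions imposed on $f$ in (1) and (2) of Proposition \ref{p_rigid}, for almost all $N$. Apply this to an Artinian quotient $A$ of $\cD/\fm_{R_\infty}\cD$, taking $f_0$ to factor through $k$. We find that $A$ is generated over $k$ by the $x_{i,1}$, each of which is a root of $\det(X - \rb(\sigma_i))$. So $\dim_k A \leq n^\mu$, and $\cD$ is finite over $R_\infty$. As $R_\infty$ is a domain and $\dim \cD \geq \dim R_\infty$, the map $\Spec \cD \to \Spec R_\infty$ is surjective.

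\emph{Step 6: conclusion.} The representation $\rho$ and its graded characters define maps $\eta_N : B_N^0 \to \cO$, with the framing variables sent to 0. Restricting to the places above $p$ and evaluating the $y_{j,N}$ gives maps $R_\infty \to \cO$. Their limit extends to a map $\eta : \cD \to \cO'$, where $\cO'$ is the ring of integers of a finite extension of $E$.

For each $c$, apply Proposition \ref{p_rigid} to $\eta$ and $\eta_N$ modulo $\varpi^c$, for almost all $N$. We get $\eta(t_i) = 0$. The restriction of $\eta$ to $\tL$ is $\kappa$.

Since $\eta$ lies in the support of $H_*(C_\infty)$, the homology of $C_\infty \otimes_\eta \cO'$ has positive rank. So $H_*(C_N \otimes_\eta \cO'/\varpi^c)$ contains $\cO'/\varpi^c$ for almost all $N$. If $\lambda \in \cO$ kills $H_*(\cO_c(\kappa))$, then $\lambda^{h+1}$ kills this homology, by (\ref{e_fiber}) and (\ref{e_kos}). If this holds for all $c$, then $\lambda = 0$.
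\end{proof}

\section{Potential automorphy with good reduction}\label{s_pot}

In this section $q > 3$ is a power of $p$, and $m = q^n - 1$. Our aim is the following result.

\begin{theorem}\label{t_pot}
Let $F_0$ be an imaginary CM field containing $\zeta_m$, let $\rb : G_{F_0} \to \GL_n(\bF_q)$ be absolutely irreducible, and let $F^{\mathrm{av}}/F_0$ be a finite extension. Then there are a finite CM extension $F/F_0$, linearly disjoint from $F^{\mathrm{av}}$, and a regular algebraic cuspidal representation $\pi$ of $\GL_n(\bA_F)$ of weight 0, such that $\overline{r_\iota(\pi)}$ is a twist of $\rb|_{G_F}$ and conditions \textup{(b)} and \textup{(c)} of \S\ref{ss_setup} hold.
\end{theorem}

\subsection{A family of hypersurfaces}

Consider the smooth projective family
\[ \mathcal X_t : \quad X_0^m + X_1^m + \dots + X_m^m = m t X_1 \cdots X_m \]
over $T = \Spec \bZ[1/m, \zeta_m][t, 1/(t^m - 1)]$. The group $H = \{ \zeta \in \mu_m^m : \prod \zeta_i = 1 \}$ acts on the coordinates $X_1, \dots, X_m$.

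Let $\mathcal A = \{ 1, q, \dots, q^{n-1} \} \subset \bZ/m$. Let $a = (a_1, \dots, a_m)$ consist of $n+1$ zeros and of each non-zero class outside $\mathcal A$, taken once. Then $\sum a_i = m(m-1)/2 - m/(q-1)$, which is non-zero in $\bZ/m$ because $q > 3$. For each prime $\ell$, identify $\overline{\bQ}_\ell$ with $\mathbb C$ (by $\iota$ if $\ell = p$). Let $\cF_\ell$ be the lisse sheaf on $T[1/\ell]$ given by the eigenspace of $\zeta \mapsto \prod \zeta_i^{a_i}$ in $H^{m-1}(\mathcal X_t, \overline{\bQ}_\ell)$. These sheaves are pure of weight $m-1$ and form a compatible system with coefficients in $\bQ(\zeta_m)$.

\begin{proposition}\label{p_fam}
\begin{enumerate}
\item The sheaf $\cF_\ell$ has rank $n$, and its fiber at $0$ is a sum of algebraic Hecke characters. For each embedding of the base field, the Hodge--Tate weights of a fiber are $n$ consecutive integers.
\item The geometric local monodromy has order $q-1$ at $t \in \mu_m$, and is regular unipotent at $\infty$.
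\item The residual geometric monodromy group of $\cF_p$ is conjugate to $\GL_n(\bF_q)$. For all large $\ell \equiv 1 \bmod m$, that of $\cF_\ell$ contains $\SL_n(\bF_\ell)$.
\end{enumerate}
\end{proposition}

\begin{proof}
For (1), we use the cohomology of the Fermat hypersurface $\mathcal X_0$ \cite[\S 7]{Del82}. The eigenspace is a sum of Jacobi sum characters, one for each $j \in \bZ/m$ such that no $a_i + j$ vanishes. There are $n$ such $j$. Up to sign and a shift, the Hodge degree is $w(j) = \sum_i \langle (a_i + j)/m \rangle$, where $\langle \cdot \rangle$ is the fractional part. For $0 < j < m$, the difference $w(j) - w(j-1)$ is 1 if $j$ is one of these $n$ values, and 0 otherwise. So the degrees are consecutive. The same holds for each Galois conjugate of $a$, and Hodge numbers are constant in the family.

We next identify $\cF_\ell$ with a hypergeometric sheaf, by the method of \cite{Kat09}. Let $\bF$ be a finite field over $\bZ[1/m\ell, \zeta_m]$, of order $Q$, with additive character $\psi$ and Gauss sums $g(\cdot)$. Identify $\bZ/m$ with the characters of $\bF^\times$ of order dividing $m$. Write $\chi_i$ for $a_i$, and put $\chi = \prod \chi_i \neq 1$. We take $t \neq 0$, and write $\doteq$ for equality up to a summand independent of $t$.

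The locus $X_0 = 0$ contributes nothing to the eigenspace, because $\mu_m \subset H$ acts trivially on it. The locus $X_1 \cdots X_m = 0$ is independent of $t$. On the rest, put $X_0 = 1$, $u_i = X_i^m$ and $w = \prod X_i$. The trace formula gives $(-1)^{m-1} \tr(\Frob \mid \cF_{\ell,t}) \doteq \mathsf S(-1)$, where $\mathsf S(y)$ is the sum of $\prod \chi_i(u_i)$ over non-zero $u_i, w$ with $w^m = \prod u_i$ and $\sum u_i - mtw = y$. Since $\mathsf S(cy) = \chi(c) \mathsf S(y)$, we have
\[ \chi(-1) g(\chi) \mathsf S(-1) = \sum_y \psi(y) \mathsf S(y) = \frac{1}{Q-1} \sum_\theta \theta^m(-mt)\, g(\theta^{-m}) \prod_i g(\theta\chi_i), \]
where $\theta$ runs over the characters of $\bF^\times$. The terms with $\theta^m = 1$ are independent of $t$. Applying the Hasse--Davenport product formula to the others, we see that this is
\[ \doteq\ Q^{1-n} \prod_{\eta^m = 1,\, \eta \neq 1} g(\eta) \ \cdot\ \frac{1}{Q-1} \sum_\theta \theta(t^m)\, g(\theta)^n \prod_{\eta \in \mathcal A} (\theta\eta)(-1)\, g(\theta^{-1}\eta^{-1}). \]
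The second factor is minus the trace at $t^{-m}$ of Katz's hypergeometric sheaf $\mathcal H$ with $n$ trivial upper characters and lower characters $\mathcal A$. By \cite[Theorem 8.4.2]{Kat90}, $\mathcal H$ is tame and geometrically irreducible of rank $n$ on $\mathbb P^1 - \{0, 1, \infty\}$. Its local monodromy is regular unipotent at 0, a pseudo-reflection at 1, and the sum of the characters in $\mathcal A$ at $\infty$.

By the Hasse--Davenport lifting formula, the constant relating the two traces is multiplicative in the degree of $\bF$. So the trace functions of $\cF_\ell$ and of a constant twist of $[t^{-m}]^* \mathcal H$ differ by a quantity depending only on $\bF$. The ranks are equal, so by Chebotarev's theorem the two characters agree on the geometric fundamental group. The pullback of $\mathcal H$ is geometrically semisimple and has a regular unipotent local monodromy, so it is irreducible. The two sheaves are therefore geometrically isomorphic. By tame specialization, the same description of the monodromy holds in characteristic zero.

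By Levelt's theorem \cite[Theorem 3.5]{BH}, the monodromy group of $\mathcal H$ is topologically generated by the companion matrices $A$ of $\prod_{j<n} (X - \zeta^{q^j})$ and $B$ of $(X-1)^n$, for a primitive $m$-th root of unity $\zeta$. The pseudo-reflection $A^{-1}B$ has determinant of order $q-1$, which proves (2). The monodromy group of $\cF_\ell$ is a normal subgroup containing $A^{-1}B$ and $B^m$.

Modulo $p$, $A$ is an element of order $q^n - 1$ in $\GL_n(\bF_q)$. Such an element and a pseudo-reflection of order greater than 2 generate $\GL_n(\bF_q)$. This follows from Kantor's classification of the groups containing a Singer cycle \cite{Kan}; see \cite[Theorem 7]{Lew}. The normal closure of $A^{-1}B$ is then the whole group, since $q > 3$ and its determinant generates $\bF_q^\times$.

In characteristic zero, the logarithms of the conjugates of $B$ generate a semisimple Lie algebra, since they generate an ideal in the derived algebra of a reductive one. It contains a regular nilpotent, so it acts irreducibly. It is normalized by a pseudo-reflection of determinant different from $\pm 1$, so it is $\mathfrak{sl}_n$ \cite[Theorem 1.4]{Kat90}. These logarithms therefore generate $\mathfrak{sl}_n$ modulo all large split primes of $\bQ(\zeta_m)$. By Nori's theorem \cite{Nor}, the conjugates of $B^m$ then generate $\SL_n(\bF_\ell)$.
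\end{proof}

\subsection{Integral points}

Moret-Bailly's theorem leaves one place uncontrolled. On a curve, we can also push the point towards infinity at that place.

\begin{lemma}\label{l_mb}
Let $Y$ be a smooth projective geometrically connected curve over a number field $L$. Let $u$ be a non-constant function, regular on a non-empty open $Y^\circ$, let $\Gamma$ be a finite quotient of $\pi_1(Y^\circ)$, and let $C > 0$. Let $\Sigma$ be a finite set of places of $L$, containing the infinite places and none above $p$. For $w \in \Sigma$, let $L'_w/L_w$ be finite Galois and let $\Omega_w \subset Y^\circ(L'_w)$ be non-empty, open and Galois-stable. Then there is a closed point $P \in Y^\circ$ such that:
\begin{enumerate}
\item For $w \in \Sigma$, every $\overline{L}_w$-point above $P$ lies in $\Omega_w$.
\item $u(P)$ is integral at all places not above $\Sigma$ or $p$.
\item $|u(P)|_v > C$ for all $v \mid p$.
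\item The map $G_{L(P)} \to \Gamma$ is surjective.
\end{enumerate}
\end{lemma}

\begin{proof}
By Chebotarev's theorem for an integral model of $Y^\circ$, each conjugacy class of $\Gamma$ is the Frobenius class of an $L_w$-point at which $u$ is integral, for infinitely many $w$. Add one such $w$ to $\Sigma$ for each class, with $\Omega_w$ a small neighborhood of the point. Then (1) implies (4), since a proper subgroup misses some conjugacy class.

Call a closed point admissible if it satisfies (1) and (2). Apply \cite[Th\'eor\`eme 1.3]{MB} to the normalization in $L(Y)$ of the affine $u$-line over $\cO_L[1/p\Sigma]$. That theorem gives an integral point satisfying prescribed open conditions at $\Sigma$, provided that some place is subject to no condition; here the places above $p$ are free. So admissible points exist. Shrinking one $\Omega_w$, we see that there are infinitely many.

Let $D$ be the reduced polar divisor of $u$, and put $L_p = L \otimes \bQ_p$. Call an effective divisor over $L_p$ large if it is supported in $\{ |u| > C \} \cup D$. For $e \gg 0$, the map $\mathrm{Sym}^{e \deg D} Y \to \Pic_Y$ is smooth. So the classes of large divisors include $e[D] + J_0$ for an open subgroup $J_0 \subset \Pic^0_Y(L_p)$, and hence $e'[D] + J_0$ for every $e' \geq e$.

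The preimage of $\bZ[D] + J_0$ has finite index in $\Pic(Y)$. We can therefore find a sum $E_0$ of distinct admissible points such that $E_0 - D$ is equivalent over $L_p$ to a large divisor. Largeness is an open condition on the linear system, and $L$ is dense in $L_p$. So there is $f \in L(Y)$ with divisor $E_0 - E_1$, where $E_1 \geq D$ is large.

If $E_0$ and $E_1$ have a point in common, we are done. Otherwise $f$ is \'etale above 0, and $u$ is integral over $L[f]$, hence over $\cO_L[1/b][f]$ for some integer $b \geq 1$. Choose $c \in \bZ[1/p]$ which is very large at $p$, and very small at $\Sigma$ and at the primes other than $p$ dividing $b$. Let $P$ be a closed point of $f^{-1}(c)$. By the implicit function theorem and continuity of roots, $P$ satisfies (1) and (3), and (2) at the places dividing $b$. At the remaining places, (2) follows from the integrality of $c$.
\end{proof}

\subsection{Proof of Theorem \ref{t_pot}}

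We use two results about a CM field $F$. The first is \cite[Theorem 1.4]{Qia}. Let $\varrho : G_F \to \GL_n(\overline{\bQ}_\ell)$ be unramified almost everywhere, and potentially semistable and ordinary of regular weight above $\ell$. Suppose that $\overline{\varrho}$ is absolutely irreducible and decomposed generic, that $\overline{\varrho}(G_{F(\zeta_\ell)})$ is enormous, and that $\overline{\varrho}$ is scalar on some element of $G_F - G_{F(\zeta_\ell)}$. Then $\varrho$ becomes automorphic over a CM extension linearly disjoint from any given finite extension. The automorphic representation has the weight prescribed by the Hodge--Tate weights (\cite[Theorem 6.1.2]{ACC}; see also \cite{AHTW}).

The second is Varma's theorem \cite{Var}. At a place $v \nmid \ell$, the Weil--Deligne representations attached to $\Pi_v$ and to the $\ell$-adic representation of a regular algebraic cuspidal $\Pi$ have the same semisimplification. The monodromy operator of the first has rank at least that of the second.

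We may assume that $F^{\mathrm{av}}$ is Galois over $F_0$ and contains the field cut out by $\rb$. The normalizer of $\GL_n(\bF_q)$ in $\GL_n(\overline{\bF}_p)$ is $\overline{\bF}_p^\times \GL_n(\bF_q)$. So the reduction of $\cF_p$ defines a homomorphism $\pi_1(T_{F_0}) \to \PGL_n(\bF_q)$, surjective on the geometric fundamental group. Let $Y_0 \to T_{F_0}$ be the finite \'etale cover of isomorphisms between this $\PGL_n(\bF_q)$-torsor and the one defined by $\rb$. It is geometrically connected.

Put $L = F_0^+$, and choose a non-zero $\beta \in \cO_{F_0}$ with $(\beta/\beta^c)^m \neq 1$. Let $Y^\circ \subset \mathrm{Res}_{F_0/L} Y_0$ be the preimage of the line $t = \beta u$, $u \in \mathbb A^1_L$, and let $Y$ be its smooth compactification. Geometrically, $Y^\circ$ is the fiber product of two connected Galois covers of the $u$-line, whose finite branch points lie in the disjoint sets $\beta^{-1}\mu_m$ and $(\beta^c)^{-1}\mu_m$. Since the affine line is simply connected, $Y$ is geometrically connected. It has points above $u = 0$ over every real completion of $L$.

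Choose a prime $l' \nmid pm$ which splits completely in $F_0$ and in the residue field of a point of $Y^\circ$ above $u = 0$. Then choose a large prime $\ell \equiv 1 \bmod m$, with $\ell \nmid pl'$ and $\ell$ unramified in $F_0$. By purity, we can arrange that no ratio of Frobenius eigenvalues of $\cF_{\ell,0}$ above $l'$ is congruent to $l'$. We also take $\ell > \deg u$. Then the residual geometric monodromy group of $\cF_\ell$ over $Y^\circ$ still contains $\SL_n(\bF_\ell)$, which is generated by elements of order $\ell$.

Apply Lemma \ref{l_mb} with $\Sigma$ the set of places above $\infty$, $m$, $\ell$ and $l'$. Take $L'_w = L_w$ above $\infty$ and $l'$. Elsewhere take $L'_w$ to contain $F_0$ and to split the fiber above $u = 0$. Let $\Omega_w$ be the set of points at which $|u|_w$ is sufficiently small. Choose $\Gamma$ to determine both $F^{\mathrm{av}}(\zeta_\ell)$ and the reduction of $\cF_\ell$.

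We obtain a CM field $F = F_0 L(P)$, linearly disjoint from $F^{\mathrm{av}}(\zeta_\ell)$ over $F_0$, in which $l'$ splits completely. The element $t = \beta u(P) \in F$ is integral outside $p$, close to 0 above $m\ell l'$, and of negative valuation at every place above $p$. Let $\varrho_p$ and $\varrho_\ell$ be the fibers of $\cF_p$ and $\cF_\ell$ at $t$. Then $\overline{\varrho}_p$ is a twist of $\rb|_{G_F}$, and $\SL_n(\bF_\ell) \subset \overline{\varrho}_\ell(G_F) \subset \GL_n(\bF_\ell)$.

We check Qian's hypotheses for $\varrho_\ell$. The image of $G_{F(\zeta_\ell)}$ contains $\SL_n(\bF_\ell)$, so it is enormous for large $\ell$. The projective image has abelianization of order at most $n < [F(\zeta_\ell) : F]$, which gives the scalar element. The prime $l'$ shows that $\overline{\varrho}_\ell$ is decomposed generic.

Above $\ell$, the variety $\mathcal X_t$ has the same smooth reduction as $\mathcal X_0$. So $\varrho_\ell$ is crystalline there, with the same crystalline Frobenius and Hodge--Tate weights as $\cF_{\ell,0}$. As $\ell$ splits in $\bQ(\zeta_m)$, the latter is a sum of unramified twists of distinct powers of the cyclotomic character. Thus the Newton and Hodge polygons of $\varrho_\ell$ agree, and it is ordinary \cite[Lemma 2.2]{BLGHT}.

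After enlarging $F$, keeping it disjoint from $F^{\mathrm{av}}$, we find that $\varrho_\ell$ comes from a regular algebraic cuspidal $\Pi$. By compatibility, $r_\iota(\Pi) \cong \varrho_p$. We now determine the local components of $\Pi$.

If $v \mid p$, then $v \nmid m\ell$ and $v(t) < 0$. By Abhyankar's lemma, inertia at $v$ acts on $\varrho_\ell$ through an open subgroup of the local monodromy at $\infty$, which is regular unipotent. Varma's theorem shows that $\Pi_v$ is a twist of the Steinberg representation.

If $v \nmid p$, we claim that no ratio of two eigenvalues of a Frobenius lift on $\varrho_p$ is $q_v$ times a root of unity. This condition is insensitive to finite extension of $F_v$. Suppose first that $v \nmid m$. By Proposition \ref{p_fam}(2) and Abhyankar's lemma, the pullback of $\cF_p$ extends to a lisse sheaf on the smooth affine curve $y^m = t^m - 1$ over $\bZ[1/mp, \zeta_m]$. The extension is pure \cite[1.8.10]{Del80}. As $t$ is integral at $v$, it lifts to an integral point of this curve over an extension of $F_v$, and the claim follows.

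Suppose next that $v \mid m$. The claim holds for the fiber at 0, which is a sum of Hecke characters of the same weight. Over the fixed field $L'_w$, the characteristic polynomial of a Frobenius lift varies continuously with $u$, by Krasner's lemma. Its roots have bounded degree over $\bQ_p$, so only finitely many roots of unity are relevant. The claim therefore holds if $\Omega_w$ was chosen small enough.

By the claim and Varma's theorem, both monodromy operators vanish at every $v \nmid p$. The Hodge--Tate weights are consecutive, so we can twist $\Pi$ by an algebraic Hecke character to have weight 0. Its central character then has finite order, and so do the characters twisting the Steinberg representations above $p$.

Finally, we make a solvable CM base change with sufficiently large completions at $p$ and at the ramified places, preserving disjointness from $F^{\mathrm{av}}$ (\cite[Lemma 4.1.2]{CHT}, \cite{AC}). The resulting $\pi$ is cuspidal, because its Galois representation stays irreducible, and it satisfies (b) and (c). \qed

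\section{Induced families and Leopoldt's conjecture}\label{s_leo}

\begin{proof}[Proof of Theorem \ref{main}]
We first choose the residual representation. The field $K\bQ^\ab$ is Hilbertian \cite[Theorem 16.11.3]{FJ}, so it has extensions of every degree. It is therefore contained in an extension of $\bQ^\ab$ of degree $n$. By descent, we find an imaginary abelian field $F_1$ and an extension $M_1/F_1$ of degree $n$, linearly disjoint from $\bQ^\ab$ over $F_1$, with $K \subset M_1$.

Let $l > \max(p, [M_1 : \bQ])$ be a prime. Take a rational prime which splits completely in $M_1(\zeta_l)$. By the Grunwald--Wang theorem, there is a character $\overline{\chi} : G_{M_1} \to \mu_l \subset \overline{\bF}_p^\times$ ramified at exactly one of the places above it. The representation $\overline{\sigma} = \Ind_{M_1}^{\bQ} \overline{\chi}$ is monomial, with lines indexed by the embeddings $\tau$ of $M_1$. Its image contains $\diag(\zeta_l, 1, \dots, 1)$, hence all diagonal matrices with entries in $\mu_l$. The representation $\rb = \Ind_{M_1}^{F_1} \overline{\chi}$ is the summand of $\overline{\sigma}|_{G_{F_1}}$ indexed by the embeddings which are the identity on $F_1$.

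Let $\Omega$ be the compositum of all CM fields, and let $c$ be a complex conjugation. Every commutator $[g,c]$ lies in $G_\Omega$. So $\overline{\sigma}(G_\Omega)$ contains every diagonal matrix $(\zeta_\tau)_\tau$ with $\zeta_\tau \in \mu_l$ and $\zeta_{c\tau} = \zeta_\tau^{-1}$. Since $F_1$ is imaginary, it follows that $\rb(G_\Omega) \supset \mu_l^n$. It also follows that $\overline{\sigma}(g)$ has distinct eigenvalues for some $g \in G_\Omega$. By Chebotarev's theorem applied to $g$, every twist of $\rb|_{G_F}$ is decomposed generic, for every CM field $F \supset F_1$.

Choose a power $q > 3$ of $p$ with $q \equiv 1 \bmod l$, so that $\rb$ has values in $\GL_n(\bF_q)$. Let $F_0 \supset F_1$ be an abelian field containing $\zeta_{q^n-1}$, $\zeta_{p^3}$, and an imaginary quadratic field in which $p$ splits. Let $F^{\mathrm{av}}$ be the first layer of the cyclotomic $\bZ_p$-extension of the field $F_0(\rb)$ cut out by $\rb|_{G_{F_0}}$. Let $F$ and $\pi$ be given by Theorem \ref{t_pot}.

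A closed subgroup of $\bZ_p$ which surjects onto $\bZ/p$ is everything, so $F$ is linearly disjoint from $F_0(\rb, \zeta_{p^\infty})$ over $F_0$. Hence $\rb(G_{F_\infty})$ contains $\rb(G_{\bQ^\ab})$, and permutes the coordinate lines transitively. By Lemma \ref{l_mon}, all the assumptions of \S\ref{ss_setup} hold.

We next construct the family. Put $M = M_1 F$ and $[F : \bQ] = 2d$. The representation $\overline{r_\iota(\pi)}$ is induced from a character of $G_M$, with Teichm\"uller lift $\chi$. By (b) and (c), the extension $M/F$ and the character $\chi$ are unramified outside $p$ and split at the places above $p$. For $v \in S_p$, order the places $w_1, \dots, w_n$ of $M$ above $v$.

Let $\Gamma$ be the maximal torsion-free pro-$p$ quotient of $\bA_M^\times/M^\times \bA_F^\times$. By class field theory, the composita of the $\bZ_p$-extensions of $M$ and of $F$ have ranks $nd + 1 + \delta(M,p)$ and $d + 1 + \delta(F,p)$. So $\Gamma$ has rank $(n-1)d + \delta(M,p) - \delta(F,p)$.

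The kernel of the $p$-adic logarithm satisfies Galois descent. So the kernels for $M_1$ and $F$ intersect in the kernel for $M_1 \cap F = F_1$, which is zero by Brumer's theorem for abelian fields \cite{Bru}. Thus $\delta(M,p) - \delta(F,p) \geq \delta(M_1,p) \geq \delta(K,p)$, and
\begin{equation}\label{e_rank}
\operatorname{rank} \Gamma \geq (n-1)d + \delta(K,p).
\end{equation}

For a character $\psi : \Gamma \to 1 + p^2\cO$, put $\rho_\psi = \epsilon^{(1-n)/2} \otimes \Ind_M^F(\chi\psi)$. Here we take the square root of $\epsilon$ with values in $1 + p^2\bZ_p$, which exists because $\zeta_{p^3} \in F$. Theorem \ref{t_lift} applies to $\rho_\psi$, with the weight
\[ \kappa_\psi(u_1, \dots, u_n) = \prod_{j=1}^n \epsilon^{j - (n+1)/2}(\Art u_j)\, \psi_{w_j}(u_j) \qquad (u_j \in \cO_{F_v}^\times). \]
This character is trivial on scalar matrices, so it defines a homomorphism $\Lambda \to \cO$. The $\kappa_\psi$ are the specializations of a single homomorphism $\kappa : \Lambda \to \cO\llbracket \Gamma \rrbracket$. This homomorphism is finite, because the local units above $p$ have open image in $\Gamma$.

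It remains to pass from $\widetilde X_U$ to $X_U$. Let $U = U^p \prod_{v \mid p} I_v(1,1)$, in the notation of \cite[\S 6]{KT}, and let $f \in \Lambda$ kill $H^*_\ord(U)_\fm$. By the control theorem \cite[Proposition 6.6]{KT}, for $b$ large in terms of $c$ there is a spectral sequence from $\mathrm{Tor}^\Lambda_*(H^*_\ord(U)_\fm, \cO_c(\kappa_\psi))$ to $H_*(X_{U(1,b)}, \cO_c(\kappa_\psi))_\fm$. So a power of $\kappa_\psi(f)$ independent of $c$ kills the latter group.

The map $\widetilde X_{U(1,b)} \to X_{U(1,b)}$ is a principal torus bundle. The Hochschild--Serre spectral sequence for the center $F^\times \subset \GL_n(F)$ is Hecke-equivariant, and takes the form
\[ H_i(X_{U(1,b)}, \cO_c(\kappa_\psi)) \otimes {\textstyle\bigwedge^j} (F^\times \cap U) \ \Rightarrow\ H_{i+j}(\widetilde X_{U(1,b)}, \cO_c(\kappa_\psi)). \]
The group $H_*(\cO_c(\kappa_\psi))$ is a direct summand of the localized abutment, since $U(1,b) \cap T_p$ has index prime to $p$ in $T_p$. It is therefore also killed by a power of $\kappa_\psi(f)$ independent of $c$. Theorem \ref{t_lift} gives $\kappa_\psi(f) = 0$ for every $\psi$, and so $\kappa(f) = 0$.

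We have shown that the annihilator of $H^*_\ord(U)_\fm$ in $\Lambda$ is contained in $\ker \kappa$. In particular, $\fm$ defines a maximal ideal of $\bT^S_\ord(U)$, and it is non-Eisenstein. Since $\kappa$ is finite, (\ref{e_rank}) gives
\[ \dim_{\Lambda[1/p]} H^*_\ord(U)_\fm[1/p] \geq \operatorname{rank} \Gamma \geq (n-1)d + \delta(K,p) = \dim \Lambda[1/p] - l_0 + \delta(K,p). \qedhere \]
\end{proof}

Corollary \ref{cor} follows at once, since $[K : K \cap \bQ^\ab]$ divides $[K : \bQ]$.

\end{document}
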